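\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gm}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\title{On the images of the mod $p$ Galois representations attached to Hilbert
modular forms over the cyclotomic $\Z_p$-extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

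\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We study the mod $p$ Galois representations attached to
Hilbert cusp forms of weight $2$ and $p$-power level over the $r$-th layer of the
cyclotomic $\Z_p$-extension of $\Q$. For every large $r$, at least $2^{p^{r/6}}$
of them have projective image $\PSL(2,\F_q)$ or $\PGL(2,\F_q)$ with $q>p^{r/6}$.
Hence infinitely many of these groups are Galois groups, unramified outside $p$,
over the cyclotomic $\Z_p$-extension of any number field. The proof needs no
numerical data.
\end{abstract}

\section{Introduction}

A modular form of level $1$ whose mod $p$ Galois representation has large image
produces a non-solvable number field ramified only at $p$. (Ramification at
infinity is allowed throughout.) Elliptic modular forms give such a field for every
$p\geq 11$ (see [14]). Dieulefait [7] obtained symplectic groups in the same way
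from genus $2$ Siegel forms, by fixing the form and letting $p$ vary. In this
article we fix $p$ and let the form vary.

Gross [9] conjectured that every prime is the only ramified prime of some
non-solvable field. The cases $p=2,3,5$ were settled in [4] and [5] by computing
Hilbert modular forms over low layers of the cyclotomic $\Z_p$-extension. For $p=7$
those computations were out of reach, and Dieulefait [8] used the tabulated
coefficients of a Siegel form instead. Each of these constructions gives finitely
many groups for a given $p$. The constructions of infinitely many linear or
symplectic groups in a fixed characteristic (see [21], [12]) force the image to be
large by means of ramification at auxiliary primes.

\medskip
\noindent Our main result (theorem \ref{main}) says that, for every odd $p$, large
images occur in all high layers of the tower, with unbounded fields of definition.
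Over the layer of degree $p^r$ there are at least $2^{p^{r/6}}$ modular
representations, unramified outside $p$, with projective image $\PSL(2,\F_q)$ or
$\PGL(2,\F_q)$ and $q>p^{r/6}$. It follows that the cyclotomic $\Z_p$-extension of
any number field has infinitely many of these groups as Galois groups with no
ramification outside $p$. In particular we get a proof of Gross's conjecture for
odd $p$ that is uniform in $p$ and does not exhibit any eigenform.

\medskip
\noindent As in [7], we go through a classification of subgroups and find, for each
small image, an equation that the Hecke eigenvalues must satisfy. The new point is
to show that some eigenform violates all the equations. We do this with the trace
formula modulo $p$, in three steps. A congruence with the trace formula over $\Q$
shows that one part of the geometric side is non-zero. Hecke operators at small
split primes bring in no new conjugacy classes, because a cyclotomic number with
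bounded conjugates cannot have a small non-trivial denominator prime to $p$.
Finally, there are so few conjugacy classes that these operators can isolate a
non-zero part.

The congruence is an instance of Smith theory, applied to Hecke operators in [2]
and [17]. The lemma on cyclotomic numbers uses short linear relations in the manner
of Konyagin [13]. Indivisible class numbers were extracted from trace identities by
Hartung [10], and Serre [15] used the trace formula to produce large coefficient
fields in characteristic $0$.

We do not treat $p=2$, we do not control which $q$ occur, and over $\Q$ itself the
simple groups are obtained only as composition factors.

\section{The setup}

Fix an odd prime $p$. Let $F_r$ be the subfield of degree $p^r$ of
$\Q(\zeta_{p^{r+1}})$, and let $F_\infty=\bigcup F_r$. We write $F=F_r$ and
$\Gamma=\Gal(F/\Q)$, and $\gp$ for the unique prime of $F$ above $p$. The letter
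$w$ denotes a finite prime of $F$ other than $\gp$. All implied constants are
independent of $r$.

Let $B$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, and let
$G$ be the algebraic group $B^\times/\mathbb{G}_m$ (see [18] for the standard facts
used below). As $p^r$ is odd, $B\otimes F$ is ramified exactly at $\gp$ and at the
infinite places. Let $\mathcal{M}_r$ be the set of maximal $\cO_F[1/p]$-orders of
$B\otimes F$. It is the restricted product, over all $w$, of the sets of vertices of
the trees of $\PGL(2,F_w)$. We denote by $d_w$ the distance in the tree at $w$.

Let $\mathfrak{P}$ be the maximal ideal of the maximal order of $B\otimes F_\gp$,
and let $D_r$ be the quotient of $G(F_\gp)$ by the image of $1+\mathfrak{P}$. This
is a dihedral group of order $2(p+1)$, with cyclic subgroup
$\F_{p^2}^\times/\F_p^\times$. A uniformizer of $B\otimes\Q_p$ has odd valuation in
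$B\otimes F_\gp$, so $D_0\to D_r$ is an isomorphism. We call this group $D$. The
action of $\Gamma$ on it is trivial.

The group $G(F)$ acts on
$$Y_r=\mathcal{M}_r\times D$$
by conjugation and left translation, with finite stabilizers and finitely many
orbits. Let $M_r$ be the group of $G(F)$-invariant functions $Y_r\to\Z$. The Hecke
operator $T_w$ sums a function over the $Nw+1$ neighbours at $w$. By a
{\it system of eigenvalues} we mean the family $(a_w)$ of eigenvalues of a common
eigenvector of the $T_w$ in $M_r\otimes\Fb$.

\begin{teo}\label{galois}
For every system of eigenvalues there is a continuous semisimple representation
$$\bar\rho:G_F\to\GL(2,\Fb),$$
unramified outside $p$, such that $\bar\rho(\Frob w)$ has trace $a_w$ and
determinant $Nw$ for all $w$. If $\bar\rho$ is irreducible, it comes from a Hilbert
cusp form over $F$ of parallel weight $2$, trivial character and level dividing
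$\gp^2$.
\end{teo}

This is standard. The system lifts to characteristic $0$ by [3, Lemme 6.11], so it
belongs to an automorphic representation of $G$ that is trivial at infinity and on
$1+\mathfrak{P}$, and unramified elsewhere. If this representation is a quadratic
character $\eta$ of the reduced norm, take $\bar\rho=\eta\oplus\eta\chi$, where
$\chi$ is the mod $p$ cyclotomic character. Otherwise apply the Jacquet--Langlands
correspondence [11] and Carayol's construction [1].

\section{The tools}

\subsection{Three classical results}

\begin{teo}[Dickson {[6]}]\label{dickson}
The projective image of a finite irreducible subgroup of $\GL(2,\Fb)$ is dihedral,
isomorphic to $A_4$, $S_4$ or $A_5$, or conjugate to $\PSL(2,\F_q)$ or
$\PGL(2,\F_q)$ for a power $q$ of $p$.
\end{teo}

\begin{teo}[Washington {[19]}]\label{wash}
The power of $2$ dividing the class number of $\Q(\zeta_{p^{r+1}})$ is bounded
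independently of $r$.
\end{teo}

\begin{teo}[Weiss {[20]}, see also {[16]}]\label{weiss}
For every number field $E$ there is a constant $C$ with the following property. If
$E'/E$ is abelian of conductor $\mathfrak{f}$, then every element of $\Gal(E'/E)$ is
the Frobenius of an unramified prime of $E$ of absolute degree one and norm at most
$(2N\mathfrak{f})^C$.
\end{teo}

\subsection{The trace formula}

Let $k:Y_r\times Y_r\to\Z$ be $G(F)$-invariant, with each $k(y,\cdot)$ of finite
support. It is the kernel of an operator on $M_r$. Adding the diagonal entries, we
find that the trace of this operator is
\begin{equation}\label{tf}
\sum_{y\in G(F)\backslash Y_r}\frac{1}{|G(F)_y|}\sum_{\gamma\in G(F)}k(y,\gamma y)
=\sum_{z=(y,\gamma)}\frac{k(y,\gamma y)}{|G(F)_z|}.
\end{equation}
The last sum is over the $G(F)$-orbits in $Y_r\times G(F)$, the action on the second
factor being conjugation. Subscripts denote stabilizers.

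For $\gamma\in G(F)$ put $s(\gamma)={\rm trd}(\tilde\gamma)^2/{\rm nrd}(\tilde\gamma)$,
where $\tilde\gamma$ is any representative in $B\otimes F$. If $s=s(\gamma)$ is not
$0$ or $4$, then $\tilde\gamma$ generates the field $F(\gamma)=F(\sqrt{s(s-4)})$.

\begin{lema}\label{elements}
Let $\gamma\in G(F)$ and $s=s(\gamma)$.
\begin{enumerate}
\item[(a)] All conjugates of $s$ lie in $[0,4]$, and $\ord_w s\geq-d_w(x,\gamma x)$
for all $x\in\mathcal{M}_r$.
\item[(b)] If $w\nmid2$ and $s(s-4)$ is a unit at $w$, then the fixed set of $\gamma$
in the tree at $w$ is a line if $w$ splits in $F(\gamma)$, and a single vertex
otherwise.
\item[(c)] If the image of $\gamma$ in $D$ has order greater than $2$, then $s$ and
$s-4$ are units at $\gp$. The centralizer of $\gamma$ is then
$F(\gamma)^\times/F^\times$, and it has no element of order $p$.
\end{enumerate}
\end{lema}

\begin{proof}
(a) The first claim holds because $B$ is definite. For the second, identify $x_w$
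with $M_2(\cO_w)$. A primitive integral matrix representing $\gamma$ has determinant
of valuation $d_w(x,\gamma x)$.

(b) We can scale $\tilde\gamma$ so that its trace, determinant and discriminant are
units. It then generates the maximal order of an unramified quadratic algebra, and
the fixed vertices are the maximal orders containing it.

(c) Locally $\gamma$ is represented by a unit whose residue $\alpha\in\F_{p^2}$
satisfies $\alpha^p\neq\pm\alpha$. So $s\equiv(\alpha+\alpha^p)^2/\alpha^{p+1}$ is
not $0$ or $4$ modulo $\gp$. Since ${\rm trd}(\tilde\gamma)\neq0$, an element that
commutes with $\tilde\gamma$ up to a scalar commutes with it. If
$b\in F(\gamma)^\times/F^\times$ had order $p$, then $b/\bar b$ would be a primitive
$p$-th root of unity. This is impossible, because $\gp$ is unramified in $F(\gamma)$
and ramified in $F(\zeta_p)$.
\end{proof}

\subsection{Orbital sums on a tree}

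Consider a tree of valency $\nu+1$ with adjacency operator $T$. The sum over the
vertices at distance $j$ is a polynomial $A_j$ in $T$, where
$$A_1=T,\qquad A_2=T^2-\nu-1,\qquad A_{j+1}=TA_j-\nu A_{j-1}\quad(j\geq2).$$
Define also $C_0=2$, $C_1=T$ and $C_{j+1}=TC_j-\nu C_{j-1}$. Thus
$C_j(\alpha+\beta)=\alpha^j+\beta^j$ whenever $\alpha\beta=\nu$.

Let $\gamma$ be an automorphism of the tree that fixes a vertex $x_0$. It moves a
vertex at distance $i$ from its fixed set by the distance $2i$. For a polynomial $f$,
let $f(x,x')$ be the kernel of $f(T)$, and consider $\sum f(x,\gamma x)$, the sum over
the vertices $x$ whose nearest fixed vertex is $x_0$. We call this sum $\mu^+(f)$
when the fixed set is a line, and $\mu^-(f)$ when it is $\{x_0\}$. Note that
$\mu^\pm(1)=1$.

\begin{lema}\label{tree}
Put $e^-=C_2/2$, $e^+=1-e^-$ and $\Delta=(\nu+1)^2-T^2$.
\begin{enumerate}
\item[(a)] $\mu^+(e^+)=\mu^-(e^-)=1$ and $\mu^+(e^-)=\mu^-(e^+)=0$.
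\item[(b)] $\mu^-(\Delta f)=(\nu^2-1)\mu^+(f)$ for every $f$.
\item[(c)] If $p\nmid\nu$, then for every $d$ the form $(f,f')\mapsto\mu^+(ff')$ is
non-degenerate on the polynomials over $\Fb$ of degree at most $d$.
\end{enumerate}
\end{lema}

\begin{proof}
Counting vertices gives $\mu^\pm(A_j)=0$ for odd $j$, and
$\mu^\pm(A_{2i})=(\nu\mp1)\nu^{i-1}$ for $i\geq1$. For $j\geq1$ we have
$C_{j+2}-C_j=A_{j+2}-\nu A_j$: check $j=1,2$ and use the recurrence. So $\mu^\pm$
vanishes on $C_{j+2}-C_j$. Since $C_1=A_1$ and $C_2=A_2+1-\nu$, we obtain
$$\mu^+(C_j)=0\quad(j\geq1),\qquad\mu^-(C_j)=1+(-1)^j\quad(j\geq0).$$
This proves (a). Part (b) holds for $f=1$ because $\Delta=\nu^2+1-C_2$, for $f=C_1$
by parity, and for $f=C_j$ with $j\geq2$ because
$\Delta C_j=(\nu^2+1)C_j-C_{j+2}-\nu^2C_{j-2}$. Finally
$C_iC_j=C_{i+j}+\nu^jC_{i-j}$ for $i\geq j$. Hence $1,C_1,C_2,\dots$ are orthogonal,
with $\mu^+(C_j^2)=2\nu^j$ for $j\geq1$, and (c) follows.
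\end{proof}

\subsection{A congruence between $F$ and $\Q$}

Let $Z_r$ be the set of pairs $(y,\gamma)\in Y_r\times G(F)$ such that the image of
$\gamma$ in $D$ has order greater than $2$. By lemma \ref{elements}(c), the
stabilizers of its points have order prime to $p$. The group $G(F)\rtimes\Gamma$ acts
on $Z_r$.

The ring $\cO_F[1/p]$ is \'etale and Galois over $\Z[1/p]$. By descent, extension of
scalars identifies $\mathcal{M}_0$ with $\mathcal{M}_r^\Gamma$, and it preserves
distances in the trees. Therefore $Z_r^\Gamma=Z_0$.

\begin{lema}\label{smith}
Let $\vartheta:Z_r\to\Z$ be invariant under $G(F)\rtimes\Gamma$ and supported on
finitely many orbits. Then
$$\sum_{z\in G(F)\backslash Z_r}\frac{\vartheta(z)}{|G(F)_z|}\equiv
\sum_{z\in G(\Q)\backslash Z_0}\frac{\vartheta(z)}{|G(\Q)_z|}\pmod p.$$
\end{lema}

\begin{proof}
The $p$-group $\Gamma$ permutes the terms on the left, so only the $\Gamma$-stable
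orbits matter modulo $p$. Let $z$ lie in a stable orbit. Its stabilizer in
$G(F)\rtimes\Gamma$ is an extension of $\Gamma$ by $G(F)_z$. A Sylow $p$-subgroup
maps isomorphically onto $\Gamma$, so it is the graph of a cocycle. The set
$H^1(\Gamma,G(F))$ classifies the quaternion algebras over $\Q$ that become
isomorphic to $B$ over $F$, and it is trivial because $[F:\Q]$ is odd. Hence the
Sylow subgroup is conjugate to $\Gamma$, and the orbit meets $Z_0$.

Suppose that $z$ and $hz$ both lie in $Z_0$, with $h\in G(F)$. Then $\Gamma$ and
$h^{-1}\Gamma h$ are Sylow subgroups of the stabilizer of $z$, so they are conjugate
under $G(F)_z$. After multiplying $h$ on the right by an element of $G(F)_z$ we may
assume that it normalizes $\Gamma$, which means that $h\in G(\Q)$. Thus the stable
orbits correspond bijectively to $G(\Q)\backslash Z_0$. Finally, for $z\in Z_0$ we
have $|G(F)_z|\equiv|G(F)_z^\Gamma|=|G(\Q)_z|\pmod p$.
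\end{proof}

\subsection{Cyclotomic numbers with bounded conjugates}

\begin{lema}\label{gap}
Let $\zeta$ be a root of unity of order $P=p^{r+1}$, and let $\beta\geq1$. Consider
the numbers $x\in\Q(\zeta)$ whose conjugates all have absolute value at most $\beta$.
\begin{enumerate}
\item[(a)] At most $(2P+1)^{p^2\beta^2}$ of them are algebraic integers.
\item[(b)] Let $m\geq1$ be an integer with $8p^2\beta^2m^5<p^r$. If
$\gm x\subset\Z[\zeta]$ for a non-zero ideal $\gm$ of $\Z[\zeta]$ of norm at most
$2^m$, then $px\in\Z[\zeta]$.
\end{enumerate}
\end{lema}

\begin{proof}
For $i\in\Z/P\Z$ put $x_i=p^{-r}\Tr(x\zeta^i)\in\Q$. Fourier inversion and
Parseval's identity on $\Z/P\Z$ give
\begin{equation}\label{fourier}
\sum_ix_i\zeta^{-i}=px,\qquad\sum_ix_i^2\leq p^2\beta^2.
\end{equation}
The trace of every power of $\zeta$ is divisible by $p^r$, so the $x_i$ are integers
when $x$ is integral. The vector $(x_i)$ is then a sum of at most $p^2\beta^2$ signed
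unit vectors. This proves (a).

For (b), let $R$ be any set of $m+1$ integers in $[0,p^r)$. Two of the $2^{m+1}$
subset sums of the $\zeta^a$, $a\in R$, are congruent modulo $\gm$. So $\gm$ contains
an element
$$y=\sum_{a\in R}c_a\zeta^a,\qquad c_a\in\{0,\pm1\}\ \mbox{not all zero},$$
and $y\neq0$ because $p^r\leq[\Q(\zeta):\Q]$. Let $\varepsilon_i$ be $x_i$ minus a
nearest integer. Since $xy$ is integral,
\begin{equation}\label{relation}
\sum_{a\in R}c_a\varepsilon_{i+a}\in\Z\qquad\mbox{for all }i.
\end{equation}

Let $\eta=\max|\varepsilon_i|=|\varepsilon_{i_0}|$, and suppose that
$\eta\geq1/(m+1)$. By (\ref{fourier}), the set
$W=\{a:|\varepsilon_{i_0+a}|\geq\eta/m\}$ has at most $4p^2\beta^2m^4$ elements. As
$2m|W|<p^r$, we can choose the elements of $R$ one at a time so that no difference of
two distinct ones lies in $W$. Take $b\in R$ with $c_b\neq0$, and put $i=i_0-b$ in
(\ref{relation}). One term has absolute value $\eta\leq1/2$, and the sum of the others
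has absolute value less than $\eta$. The total is then not an integer, a
contradiction.

So $\eta<1/(m+1)$, and all the sums (\ref{relation}) vanish. This says that
$y\sum\varepsilon_i\zeta^{-i}=0$. Hence $\sum\varepsilon_i\zeta^{-i}=0$, and
$px=\sum(x_i-\varepsilon_i)\zeta^{-i}$ is integral.
\end{proof}

\section{Study of the images}

In sections 4.1 to 4.3, $\bar\rho$ is the representation attached to a system of
eigenvalues $(a_w)$ over $F=F_r$.

\subsection{The reducible case}

Let $\ell_0$ be a prime with
\begin{equation}\label{l0}
\ell_0\equiv-1\pmod p,\qquad\ell_0\not\equiv-1\pmod{p^2}.
\end{equation}
It is inert in $F_\infty$, so we may regard it as a prime of $F$. Suppose that
$\bar\rho=\chi_1\oplus\chi_2$. The $\chi_i$ have order prime to $p$ and are
unramified outside $p$, so they are characters of the narrow ray class group modulo
$\gp$. The class of $\ell_0$ in that group has order at most $2$. Hence
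$\chi_i(\Frob\ell_0)=\pm1$. The product of these two values is
$\ell_0^{p^r}\equiv-1$. Therefore in the reducible case
\begin{equation}\label{red}
a_{\ell_0}=0.
\end{equation}

\subsection{The dihedral case}

A quadratic extension of $F_r$ unramified outside $p$ becomes everywhere unramified
over $\Q(\zeta_{p^{r+1}})$, by Abhyankar's lemma. As $\Q(\zeta_{p^{r+1}})/F_r$ is
cyclic, theorem \ref{wash} shows that the number of such extensions is bounded.
Distinct quadratic extensions remain distinct and non-trivial as we go up the tower.
So there is an $r_0$ such that, for $r\geq r_0$, all of them have the form $LF_r$,
where $L$ belongs to the finite set $\mathcal{L}_0$ of quadratic extensions of
$F_{r_0}$ unramified outside $p$. This set contains
$F_{r_0}(\sqrt{(-1)^{(p-1)/2}p})$. From now on $r\geq r_0$.

If $\bar\rho$ is irreducible with dihedral projective image, it is induced from $LF$
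for some $L\in\mathcal{L}_0$. Then
\begin{equation}\label{dih}
a_w=0\quad\mbox{for every $w$ inert in $LF$.}
\end{equation}

\subsection{Exceptional groups and small fields}

Put $X=p^{r/6}$, and assume that $X\geq p^2$. Suppose that the projective image is
$A_4$, $S_4$ or $A_5$, or is conjugate to a subgroup of $\PGL(2,\F_q)$ with
$q\leq X$. Then $a_w^2/Nw$ lies in $\F_{p^2}$ or in $\F_q$, respectively. In both
cases, for every $w$,
\begin{equation}\label{small}
\Phi_w(a_w)=0,\qquad\mbox{where}\quad
\Phi_w(T)=\prod_{p\leq q\leq X}\bigl((T^2/Nw)^q-T^2/Nw\bigr).
\end{equation}
The product is over powers of $p$, so $\Phi_w$ is a non-zero polynomial over $\F_p$
of degree at most $3X$.

\medskip
\noindent It remains to construct systems that violate (\ref{red}), (\ref{dih}) and
(\ref{small}).

\subsection{One term of the trace formula over $\Q$}

\begin{lema}
There is an imaginary quadratic field $K$, with units $\pm1$, in which $p$ is inert
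and whose class number $h(K)$ is prime to $p$.
\end{lema}

\begin{proof}
For $p=3,5$ take $\Q(\sqrt{-7})$. Let $p\geq7$. Among $d=3,7,\dots,4p-1$ there are
$(p-1)/2$ values for which $-d$ is not a square modulo $p$. At most
$(\sqrt{4p/3}+1)/2<(p-1)/2$ of them are three times a square. Choose another one, and
let $K=\Q(\sqrt{-d})$. A reduced form of discriminant ${\rm disc}(K)$ has first
coefficient $a\leq\sqrt{4p/3}$, and there are at most $a$ choices for its middle
coefficient. So $h(K)\leq2p/3+\sqrt{p/3}<p$.
\end{proof}

Fix such a field and embed it in $B$. Of the $p+1$ elements $\alpha\in\F_{p^2}$ of
norm $-1$, at most two satisfy $\alpha^p=\pm\alpha$. Every ray class of $K$ modulo
$p^2$ contains primes of degree one. So there is an element $\pi\in\cO_K$ whose norm
is a prime $\ell_0$ satisfying (\ref{l0}), split in $K$, and whose image $g\in D$ has
order greater than $2$.

Let $V$ be the set of primes that divide $[\cO_K:\Z[\pi]]$ and do not split in $K$.
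It contains neither $p$ nor $\ell_0$. Put
$$n=\ell_0\prod_{v\in V}v^2.$$
None of these choices depends on $r$. For each rational prime $v\neq p$, define a
function $\varphi_v$ on the non-negative integers. Its only non-zero values are
$$\varphi_{\ell_0}(1)=1;\qquad
\varphi_v(0)=1-v,\ \varphi_v(2)=1\ \mbox{ for }v\in V;\qquad
\varphi_v(0)=1\ \mbox{ for all other }v.$$
For $y=(x,u)$ and $y'=(x',u')$ in $Y_r$, put
$$k_r(y,y')=\prod_{v\neq p}\ \prod_{w\mid v}\varphi_v(d_w(x,x'))\quad\mbox{if }u'=ug,$$
and $k_r(y,y')=0$ otherwise. Let $H$ be the operator with kernel $k_r$. It lies in the
commutative algebra generated by the $T_w$ and by right translation by $g$, and it is
a multiple of $T_{\ell_0}$ in that algebra.

If $k_r(y,\gamma y)\neq0$, the image of $\gamma$ in $D$ is conjugate to $g$. So
$(y,\gamma)\in Z_r$, and by lemma \ref{elements} the number $s(\gamma)$ belongs to
$$S_r=\{s\in F:\ ns\in\cO_F,\ s\neq0,4,\ \mbox{all conjugates of $s$ lie in }[0,4]\}.$$

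\begin{lema}\label{unit}
The sum of $k_0(y,\gamma y)/|G(\Q)_z|$ over the orbits $z=(y,\gamma)$ in $Z_0$ with
$\Q(\gamma)\cong K$ is a $p$-adic unit.
\end{lema}

\begin{proof}
By the Skolem--Noether theorem we may take $\gamma\in K^\times/\Q^\times$. Suppose
that $k_0(y,\gamma y)\neq0$. At a split prime other than $\ell_0$, $\gamma$ fixes a
vertex. At $\ell_0$ it moves a vertex by the distance $1$. At a non-split prime its
norm has even valuation. So a representative of $\gamma$ generates a rational multiple
of the ideal $(\pi)$ or $(\bar\pi)$. Thus $\gamma=\pi$ or $\bar\pi$. These are
conjugate in $G(\Q)$, and we take $\gamma=\pi$.

Let $\mathbf{T}=K^\times/\mathbb{G}_m$ be the centralizer of $\pi$. Give the image of
$(\cO_K\otimes\Z_v)^\times$ volume $1$ in $\mathbf{T}(\Q_v)$. Then
$\mathbf{T}(\Q)\backslash\mathbf{T}(\mathbb{A}_f)$ has volume $h(K)$, and our sum
equals $h(K)\prod_vO_v$. Here $O_v$ is the sum, over the local
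$\mathbf{T}(\Q_v)$-orbits, of the local factor of $k_0(y,\pi y)$ divided by the volume
of the stabilizer. We compute these numbers.

At $p$, $O_p$ is the number of $u\in D$ that commute with $g$, namely $p+1$.

At $\ell_0$, $\pi$ translates a line by one step, and $O_{\ell_0}=1$.

At any other split prime, $\pi$ fixes the vertices within distance $c$ of a line,
where $c=\ord_v[\cO_K:\Z[\pi]]$. There are $v^c$ of them above each vertex of the
line, so $O_v=v^c$.

At a non-split prime $v\neq p$, the group $\mathbf{T}(\Q_v)$ is compact, and its
volume is the ramification index $e_v\in\{1,2\}$. So
$O_v=e_v^{-1}\sum_x\varphi_v(d_v(x,\pi x))$. If $v\notin V$, there are $e_v$ fixed
vertices, and $O_v=1$. If $v\in V$, the fixed tree is finite, with $t$ vertices say,
and $(v+1)t-2(t-1)$ vertices lie at distance $1$ from it. Hence
$e_vO_v=(1-v)t+(v-1)t+2=2$.

All these factors, and $h(K)$, are prime to $p$.
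\end{proof}

\subsection{Auxiliary primes}

Let $K_1,\dots,K_b$ be the fields, other than $K$, that occur as $\Q(\gamma)$ for a
pair in $Z_0$ with $k_0(y,\gamma y)\neq0$. Put
$$\mathcal{L}=\mathcal{L}_0\cup\{K_1F_{r_0},\dots,K_bF_{r_0}\}.$$
This set does not depend on $r$. It does not contain $KF_{r_0}$, because $K$ ramifies
at a prime other than $p$ and $F_{r_0}$ has odd degree.

By lemma \ref{gap}(a) with $\beta=4n$, we have $|S_r|\leq p^{O(r)}$. Call a rational
prime {\it bad} if it divides $2pn$, or divides the norm of $n^2s(s-4)$ for some
$s\in S_r$. These norms are non-zero integers of absolute value at most
$(16n^2)^{p^r}$. So there are at most $p^{O(r)}$ bad primes.

\begin{lema}\label{primes}
For each $L\in\mathcal{L}$ there is a prime $\ell_L\leq p^{O(r)}$ that is not bad and
splits completely in $KF$, such that some prime $w_L$ of $F$ above it is inert in $LF$.
\end{lema}

\begin{proof}
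Let $r'>r$. The extension $LKF_{r'}/F_{r_0}$ is abelian, and its conductor has norm
$p^{O(r')}$. Exactly $p^{r'-r}$ elements of its Galois group are trivial on $KF$ and
non-trivial on $L$. For each of them theorem \ref{weiss} gives a prime $\gq$ of
$F_{r_0}$ of degree one and norm $p^{O(r')}$. These lie above at least $p^{r'-r-r_0}$
rational primes. If $r'$ is a large enough constant multiple of $r$, one of these
rational primes is not bad. Take it for $\ell_L$, and take $w_L$ above the
corresponding $\gq$.
\end{proof}

Let $\Lambda$ be the set of all primes of $F$ above the $\ell_L$. It is stable under
$\Gamma$ and has at least $p^r$ elements. If $s(\gamma)\in S_r$, then lemma
\ref{elements}(b) applies at every $w\in\Lambda$. Let $I(\gamma)$ be the set of
$w\in\Lambda$ that are inert in $F(\gamma)$. For $I\subset\Lambda$ define
$$c(I)=\sum_{z=(y,\gamma),\ I(\gamma)=I}\frac{k_r(y,\gamma y)}{|G(F)_z|}\ \bmod p,$$
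where the sum is over the $G(F)$-orbits with $k_r(y,\gamma y)\neq0$.

\begin{lema}\label{atoms}
We have $c(\emptyset)\neq0$. At most $p^{O(r)}$ sets $I$ have $c(I)\neq0$.
\end{lema}

\begin{proof}
The second claim holds because $I(\gamma)$ depends only on $s(\gamma)\in S_r$.

For the first, note that $k_r$ and the condition $I(\gamma)=\emptyset$ are invariant
under $\Gamma$, so lemma \ref{smith} applies. On $Y_0\times Y_0$ the kernels $k_r$ and
$k_0$ have the same support. They are congruent modulo $p$, since the number of $w$
above each $v$ is a power of $p$. All the $\ell_L$ split in $K$, whereas in each $K_j$
one of them is inert. So for a pair in $Z_0$ with $k_0(y,\gamma y)\neq0$, the
condition $I(\gamma)=\emptyset$ means that $\Q(\gamma)\cong K$. Now apply lemma
\ref{unit}.
\end{proof}

\subsection{The eigenvalues satisfy no equation of small degree}

\begin{prop}\label{dense}
Let $r$ be sufficiently large. Let $J\subset\Lambda$, and let $\Psi$ be a non-zero
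polynomial over $\Fb$ in the variables $T_w$, $w\in J$, with
$$\sum_{w\in J}(\deg_w\Psi+1)\leq10X.$$
Then there is a system of eigenvalues with $a_{\ell_0}\neq0$ and $\Psi((a_w))\neq0$.
\end{prop}

\begin{proof}
Write $\mu_w^\pm$, $e_w^\pm$ and $\Delta_w$ for the objects of lemma \ref{tree} in the
variable $T_w$, with $\nu=Nw$.

\medskip
\noindent{\it Step 1: no new conjugacy classes.} Let $f$ be a polynomial over $\Fb$ in
the $T_w$, $w\in\Lambda$, with $\sum_w\deg_wf\leq50X$. We claim that on
$M_r\otimes\Fb$
\begin{equation}\label{key}
\trace(Hf)=\sum_{I\subset\Lambda}c(I)\,
\Bigl(\bigotimes_{w\in I}\mu_w^-\otimes\bigotimes_{w\notin I}\mu_w^+\Bigr)(f).
\end{equation}
By linearity we may assume that $f=\prod T_w^{j_w}$, and use (\ref{tf}). Let
$(y,\gamma)$ give a non-zero term. The image of $\gamma$ in $D$ is conjugate to $g$.
By lemma \ref{elements}, $x=ns(\gamma)$ is integral at $\gp$, its conjugates lie in
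$[0,4n]$, and $\gm x$ is integral for $\gm=\prod w^{j_w}$. By lemma \ref{primes}, the
ideal $\gm\Z[\zeta]$ has norm at most $2^m$ with $m=O(rX)$. Since
$$m^5=O(r^5p^{5r/6})=o(p^r),$$
lemma \ref{gap}(b) applies for large $r$. So $x$ is integral and $s(\gamma)\in S_r$.

At each $w\in\Lambda$ the fixed set of $\gamma$ is therefore a vertex or a line,
according as $w\in I(\gamma)$ or not. Replace each of these components of $y$ by the
nearest fixed vertex. This gives a pair $(y_0,\gamma)$ with $k_r(y_0,\gamma y_0)\neq0$,
and the construction commutes with $G(F)$. The sum of the kernel of $Hf$ over the
pairs $(y,\gamma)$ above $(y_0,\gamma)$ is
$$k_r(y_0,\gamma y_0)\prod_{w\in I(\gamma)}\mu_w^-(T_w^{j_w})
\prod_{w\notin I(\gamma)}\mu_w^+(T_w^{j_w}).$$
Dividing by $|G(F)_{(y_0,\gamma)}|$ and adding over the orbits gives (\ref{key}).

\medskip
\noindent{\it Step 2: isolating one set.} Let $\mathcal{I}$ be the family of sets $I$
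with $I\cap J=\emptyset$ and $c(I)\neq0$. By lemma \ref{atoms} it is non-empty and has
at most $p^{O(r)}$ members. If it has more than one, choose a prime that belongs to
some members and not to others, and keep the smaller of the two parts. Repeating this
$O(r)$ times leaves a single member $I_0$. The chosen primes form a set $J'$, disjoint
from $J$, and $I_0$ is the only $I\in\mathcal{I}$ with $I\cap J'=I_0\cap J'$. Put
$$\Theta=\prod_{w\in J'\cap I_0}e_w^-\prod_{w\in J'\setminus I_0}e_w^+
\prod_{w\in J}\Delta_w,\qquad\mu=\bigotimes_{w\in J}\mu_w^+.$$
Let $f$ be a polynomial in the $T_w$, $w\in J$, with $\deg_wf\leq\deg_w\Psi+2$. The
sum of the partial degrees of $\Theta\Psi f$ is at most $40X+O(r)\leq50X$. By
(\ref{key}) and lemma \ref{tree}(a),(b),
$$\trace(H\Theta\Psi f)=\mu(\Omega\Psi f),$$
where
$$\Omega=\sum_{I\cap J'=I_0\cap J'}c(I)\prod_{w\in J\cap I}((Nw)^2-1)
\prod_{w\in J\setminus I}\Delta_w.$$
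The polynomial $\Omega$ has degree at most $2$ in each variable. Only the sets $I$
disjoint from $J$ contribute to the coefficient of $\prod_{w\in J}T_w^2$, so this
coefficient is $\pm c(I_0)$. Hence $\Omega\neq0$.

\medskip
\noindent{\it Step 3: a non-zero trace.} The polynomial $\Omega\Psi$ is non-zero, and
its degree in $T_w$ is at most $\deg_w\Psi+2$. By lemma \ref{tree}(c) we can choose $f$
with $\mu(\Omega\Psi f)\neq0$. So a multiple of $T_{\ell_0}\Psi$, in a commutative
algebra of operators, has non-zero trace. Therefore $T_{\ell_0}\Psi$ is not nilpotent
on $M_r\otimes\Fb$, and it has a non-zero eigenvalue on some common eigenvector of the
$T_w$.
\end{proof}

\subsection{Conclusion}

\begin{teo}\label{main}
Let $p$ be an odd prime, and let $F_r$ be the layer of degree $p^r$ of the cyclotomic
$\Z_p$-extension of $\Q$. For every sufficiently large $r$ there are at least
$2^{p^{r/6}}$ pairwise non-isomorphic representations
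$\bar\rho:G_{F_r}\to\GL(2,\Fb)$ such that:
\begin{itemize}
\item $\bar\rho$ is unramified outside $p$;
\item $\bar\rho$ comes from a Hilbert cusp form of parallel weight $2$, trivial
character and level dividing $\gp^2$;
\item the projective image of $\bar\rho$ is conjugate to $\PSL(2,\F_q)$ or
$\PGL(2,\F_q)$, where $q>p^{r/6}$ is a power of $p$.
\end{itemize}
\end{teo}

\begin{proof}
Let $t=\lceil X\rceil$. Choose distinct primes $w_0,\dots,w_t\in\Lambda$ different from
the $w_L$, and put
$$\Psi_1=\Phi_{w_0}(T_{w_0})\prod_{L\in\mathcal{L}_0}T_{w_L}.$$
Let $\Sigma$ be the set of systems of eigenvalues at which neither $T_{\ell_0}$ nor
$\Psi_1$ vanishes. By (\ref{red}), (\ref{dih}), (\ref{small}) and theorems
\ref{galois} and \ref{dickson}, the representation attached to any system in $\Sigma$
has the three required properties. Distinct systems give non-isomorphic
representations.

The polynomials in $T_{w_1},\dots,T_{w_t}$ of degree at most $1$ in each variable form
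a space of dimension $2^t$. If $|\Sigma|<2^t$, some non-zero $\Psi_2$ in this space
vanishes on $\Sigma$. Then $\Psi=\Psi_1\Psi_2$ vanishes at every system with
$a_{\ell_0}\neq0$. But, summing over the primes just used,
$\sum(\deg_w\Psi+1)\leq5X+O(1)$. This contradicts proposition \ref{dense}.
\end{proof}

\begin{cor}
Let $p$ be an odd prime, $E$ a number field and $E_\infty$ its cyclotomic
$\Z_p$-extension. For infinitely many powers $q$ of $p$, the field $E_\infty$ has a
Galois extension unramified outside $p$ with group $\PSL(2,\F_q)$ or $\PGL(2,\F_q)$. If
$E$ contains the fields of $\mathcal{L}_0$, the group can be taken to be the simple
group $\PSL(2,\F_q)$.
\end{cor}

\begin{proof}
Take $\bar\rho$ as in theorem \ref{main}, with $q$ large. Its projective image has no
quotient of order $p$, so it does not change on restriction to $G_{F_\infty}$.
Restriction to $G_{E_\infty}$ gives a subgroup of index at most $[E:\Q]$. This subgroup
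contains the simple group $\PSL(2,\F_q)$ as soon as the order of the latter exceeds
$[E:\Q]!$. The quadratic extension cut out by $\PGL(2,\F_q)/\PSL(2,\F_q)$ is unramified
outside $p$, so the last claim follows from section 4.2.
\end{proof}

\noindent{\bf Remark:} The Galois closure over $\Q$ of the field cut out by $\bar\rho$
is unramified outside $p$, and $\PSL(2,\F_q)$ is a composition factor of its Galois
group. This proves Gross's conjecture for odd $p$.

\section{Examples}

For $p\leq7$ there is no odd irreducible two-dimensional mod $p$ representation of
$G_\Q$ unramified outside $p$ (see the introduction of [5]). The argument therefore has
no large image to start from. We display the data of section 4.4 for these primes. In
each case $h(K)=1$ and $\Z[\pi]=\cO_K$, so $V$ is empty and the unit of lemma
\ref{unit} is $p+1$.
$$\begin{array}{c|c|c|l}
p&\pi&\ell_0&\mbox{trace of $H$ on $M_0$}\\ \hline
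3&(1+\sqrt{-7})/2&2&4\,(1+\frac12)=6\\[2pt]
5&(3+\sqrt{-67})/2&19&6\,(3+1+\frac43+\frac43)=40\\[2pt]
7&(3+\sqrt{-43})/2&13&8\,(1+\frac52)=28
\end{array}$$
The terms in parentheses are the Hurwitz class numbers of discriminant $a^2-4\ell_0<0$,
for the positive integers $a\equiv\pm(\pi+\bar\pi)\pmod p$.

Each trace is divisible by $p$, as (\ref{red}) requires, although the term belonging to
$K$ is not. In a high layer of the tower, the Hecke operators at the primes of $\Lambda$
separate the terms that cancel here. This forces a system with $a_{\ell_0}\neq0$, and
hence an irreducible representation. For $p=3$ and $5$ such representations were found
over $F_2$ and $F_1$, respectively, in [5]. Theorem \ref{main} shows that the search for
Hilbert modular forms proposed there for $p=7$ succeeds in every sufficiently high
layer.

\section{Bibliography}

\noindent [1] {\it H. Carayol}, Sur les repr\'esentations $\ell$-adiques associ\'ees aux
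formes modulaires de Hilbert, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986) 409--468

\noindent [2] {\it L. Clozel}, Formes modulaires sur la $\Z_p$-extension cyclotomique de
$\Q$, Pacific J. Math. {\bf 268} (2014) 259--274

\noindent [3] {\it P. Deligne, J-P. Serre}, Formes modulaires de poids $1$, Ann. Sci.
\'Ecole Norm. Sup. {\bf 7} (1974) 507--530

\noindent [4] {\it L. Demb\'el\'e}, A non-solvable Galois extension of $\Q$ ramified at
$2$ only, C. R. Math. Acad. Sci. Paris {\bf 347} (2009) 111--116

\noindent [5] {\it L. Demb\'el\'e, M. Greenberg, J. Voight}, Nonsolvable number fields
ramified only at $3$ and $5$, Compositio Math. {\bf 147} (2011) 716--734

\noindent [6] {\it L. Dickson}, Linear groups, with an exposition of the Galois field
theory, (1901) Teubner

\noindent [7] {\it L. Dieulefait}, On the images of the Galois representations attached
to genus $2$ Siegel modular forms, J. Reine Angew. Math. {\bf 553} (2002) 183--200

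\noindent [8] {\it L. Dieulefait}, A non-solvable extension of $\Q$ unramified outside
$7$, Compositio Math. {\bf 148} (2012) 669--674

\noindent [9] {\it B. Gross}, Modular forms (mod $p$) and Galois representations,
Internat. Math. Res. Notices (1998) 865--875

\noindent [10] {\it P. Hartung}, Proof of the existence of infinitely many imaginary
quadratic fields whose class number is not divisible by $3$, J. Number Theory {\bf 6}
(1974) 276--278

\noindent [11] {\it H. Jacquet, R. Langlands}, Automorphic forms on $\GL(2)$, Lecture
Notes in Math. {\bf 114} (1970) Springer-Verlag

\noindent [12] {\it C. Khare, M. Larsen, G. Savin}, Functoriality and the inverse Galois
problem, Compositio Math. {\bf 144} (2008) 541--564

\noindent [13] {\it S. Konyagin}, Estimates for Gaussian sums and Waring's problem modulo
a prime, Trudy Mat. Inst. Steklov. {\bf 198} (1992) 111--124

\noindent [14] {\it J-P. Serre}, Congruences et formes modulaires (d'apr\`es H. P. F.
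Swinnerton-Dyer), S\'eminaire Bourbaki {\bf 416} (1971/72)

\noindent [15] {\it J-P. Serre}, R\'epartition asymptotique des valeurs propres de
l'op\'erateur de Hecke $T_p$, J. Amer. Math. Soc. {\bf 10} (1997) 75--102

\noindent [16] {\it J. Thorner, A. Zaman}, An explicit bound for the least prime ideal in
the Chebotarev density theorem, Algebra Number Theory {\bf 11} (2017) 1135--1197

\noindent [17] {\it D. Treumann, A. Venkatesh}, Functoriality, Smith theory, and the
Brauer homomorphism, Ann. of Math. {\bf 183} (2016) 177--228

\noindent [18] {\it M-F. Vign\'eras}, Arithm\'etique des alg\`ebres de quaternions,
Lecture Notes in Math. {\bf 800} (1980) Springer-Verlag

\noindent [19] {\it L. Washington}, The non-$p$-part of the class number in a cyclotomic
$\Z_p$-extension, Invent. Math. {\bf 49} (1978) 87--97

\noindent [20] {\it A. Weiss}, The least prime ideal, J. Reine Angew. Math. {\bf 338}
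(1983) 56--94

\noindent [21] {\it G. Wiese}, On projective linear groups over finite fields as Galois
groups over the rational numbers, in Modular forms on Schiermonnikoog, (2008) Cambridge
Univ. Press, 343--350

\end{document}
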